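\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}

\begin{document}
\title{Lowering the bound in Vorst's conjecture in positive characteristic}
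\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vorst's conjecture says that a $K_{d+1}$-regular algebra of dimension $d$ is regular. We show that the bound $d+1$ is far from optimal for finitely generated algebras over a perfect field of characteristic $p>d$. It can be replaced by $(2d+8)/3$ for arbitrary singularities, and by $\lfloor d/2\rfloor+4$ for isolated ones. The proof extracts Hochschild homology from the cokernel of a twisted Verschiebung, deduces that the modules of K\"ahler forms have large depth, and concludes by duality. No resolution of singularities is used.
\end{abstract}

\maketitle

\section{Introduction}

For a ring $A$ and $i\in\mathbb Z$, the \emph{Bass Nil-group} $NK_i(A)$ is the kernel of the map $K_i(A[t])\to K_i(A)$ given by $t\mapsto0$. The ring is \emph{$K_n$-regular} if $K_n(A)=K_n(A[t_1,\dots,t_r])$ for every $r$. This forces $NK_i(A)=0$ for all $i\le n$ \cite{Vo,DW}. Regular noetherian rings are $K_n$-regular for all $n$. In 1979 Vorst \cite{Vo} conjectured a converse: a $K_{d+1}$-regular algebra of dimension $d$, essentially of finite type over a field, is regular.

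The node shows that $d+1$ is the right bound for curves. Whether it is right in higher dimensions is a separate problem; Haesemeyer and Henderson-Walshe \cite{HHW} point out that no example shows it to be sharp in any dimension above one. Our main result is that it is not sharp when $p>d\ge8$, and that it is off by a constant factor.

\begin{thmA}
Let $A$ be a finitely generated commutative algebra of dimension $d$ over a perfect field of characteristic $p>d$. If $A$ is $K_n$-regular and $3n\ge 2d+8$, then $A$ is regular.
\end{thmA}

Vorst's conjecture was proved in characteristic zero by Corti\~nas, Haesemeyer and Weibel \cite{CHW}. For finitely generated algebras over a perfect field of characteristic $p$, it was proved by Geisser and Hesselholt \cite{GH} assuming resolution of singularities, and by Kerz, Strunk and Tamme \cite{KST} unconditionally. Smaller bounds are known for special singularities, such as local complete intersections in characteristic zero \cite{HW,Sh} and toric varieties \cite{HHW}. See \cite{SS} for quotient singularities. We know of no earlier bound below $d+1$ that applies to arbitrary singularities in positive characteristic.

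Our proof uses an operator resembling the twisted Verschiebung of Lafont, Prassidis and Wang \cite{LPW}, who introduced it to extend Farrell's nonfiniteness theorem \cite{Fa}. They build it from a cyclic chain of modules, and control it through the twisting functors that rotate the chain. They use its image to make Nil-groups large. We use the \emph{cokernel} of our operator, formed after dividing out the rotation, to see what the vanishing of Nil-groups says about the ring. This is done in Section \ref{versch}.

\begin{rem}
The proofs in \cite{GH,KST} exhibit a nonzero symbol in $K_{d+1}(A;\mathbb Z/p)$, built from $d+1$ independent elements of a singular maximal ideal. The symbol dies in homotopy $K$-theory because its degree exceeds the dimension, so the argument says nothing in degrees $\le d$. We work near the middle degree instead, and play two modules of forms of complementary degrees against each other.
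\end{rem}

When the singular locus is finite, the bound can be roughly halved.

\begin{thmB}
Let $A$ be as in {\bf Theorem A}, with only finitely many singular points. If $A$ is $K_n$-regular and $n\ge\lfloor d/2\rfloor+4$, then $A$ is regular.
\end{thmB}

In Section \ref{duality} we derive both theorems from a constraint on the singular locus, which involves only one polynomial variable.

\begin{thmC}
Let $A$ be as in {\bf Theorem A}, let $1\le n\le d$, and suppose that $NK_i(A)=0$ for all $i\le n$. Let $\p$ be a generic point of the singular locus of $A$, of height $h$, and put $s=\dim A/\p$. Then
$$h\ge n-1\qquad\text{and}\qquad s+\lfloor h/2\rfloor\ge n-3.$$
\end{thmC}

Combined with the multiplicity theorem of \cite{LPW}, this gives:

\begin{cor}
Let $A$ be as in {\bf Theorem A}, singular and of dimension $d\ge8$. Then $NK_i(A)$ contains $\bigoplus_\infty\mathbb Z/p$ for some $i\le\lceil(2d+8)/3\rceil$.
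\end{cor}

\begin{proof}
The deduction of {\bf Theorem A} from {\bf Theorem C} in Section \ref{AB} shows that one of these groups is nonzero. It is $p$-primary torsion \cite{We}, so it contains $\mathbb Z/p$. By \cite[Theorem B]{LPW}, a finite subgroup of a Bass Nil-group occurs with infinite multiplicity.
\end{proof}

\begin{rem}
We do not determine the optimal bound, and we prove nothing new when $p\le d$. {\bf Theorem A} improves on \cite{KST} exactly when $d\ge8$, and {\bf Theorem B} exactly when $d\ge7$. Section \ref{concluding} explains where these restrictions come from.
\end{rem}

\section{The cokernel of the Verschiebung}\label{versch}

Throughout, $k$ is a perfect field of characteristic $p$, and differential forms and Hochschild homology are taken over $k$. We use nonconnective $K$-theory. A spectrum is \emph{$n$-connective} if its homotopy vanishes in degrees $<n$.

\subsection{Facts about the cdh topology.}\label{facts}

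Let $R$ be a commutative algebra essentially of finite type over $k$. We view a functor $E$ from commutative $R$-algebras to spectra as a presheaf on separated $R$-schemes of finite type, by evaluating it on global functions. Its cdh sheafification $L_\cdh E$ depends only on the values on affine schemes. Put
$$\Phi(E)=\operatorname{fib}\big(E(R)\to L_\cdh E(R)\big).$$
We use the following known results.

\begin{enumerate}
\item The cdh sheaf condition says that certain squares are cartesian \cite{Voe}. Hence $\Phi$ is exact and commutes with colimits in $E$. The cdh cohomological dimension of $\Spec R$ is finite.
\item If $E$ commutes with filtered colimits and vanishes on henselian valuation rings, then $L_\cdh E=0$ \cite{GK,EHIK}.
\item Let $\cV$ be a valuation ring containing $k$. Then $NK_*(\cV)=0$ \cite{KM,KST}. The derived exterior powers of its cotangent complex are the modules $\Omega^j_\cV$, and these are torsion-free \cite{GR,KST}. In particular, antisymmetrization gives $\Omega^j_\cV\cong\HH_j(\cV)$.
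\item The fibre $K^{\inf}$ of $K\to\TC$ is a truncating invariant \cite{DGM}, and every truncating invariant is a cdh sheaf \cite[Theorem A.2]{LT}.
\end{enumerate}

\subsection{Cyclic chains.}

Let $B$ be a commutative $k$-algebra, and let $\alpha$ be the cyclic shift on the product ring $B^{\times p}$. An object of the Nil-category $NIL(B^{\times p};\alpha)$ of \cite{LPW} is a nilpotent cyclic chain of $p$ projective $B$-modules, and the twisting functors rotate it. The $p$-th Verschiebung of $B$ first sends $(P,f)$ to the chain with maps $\mathrm{id},\dots,\mathrm{id},f$, and then sums the terms of the chain. The second step is invariant under rotation.

To make this invariance strict, we pass to polynomial rings. Let $\cQ$ be the category with object set $\mathbb Z/p$ whose morphisms $i\to j$ are the integers $r\ge0$ with $i+r\equiv j$. The cyclic group $C_p$ acts on $\cQ$ by translation, and the evident functor from $\cQ$ to the monoid $\mathbb N$ is invariant. The linear category $B[\cQ]$ has the same modules as the twisted polynomial ring $(B^{\times p})_\alpha[t]$, while $B[\mathbb N]=B[t]$.

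\begin{defn}[Cokernel of the Verschiebung]
For a localizing invariant $E$, set
$$E^V(B)=\operatorname{cofib}\big(E(B[\cQ])_{hC_p}\longrightarrow E(B[t])\big).$$
\end{defn}

Write $NK(B)$ for the spectrum with homotopy groups $NK_i(B)$.

\begin{lem}\label{Kside}
There is a cofibre sequence $NK(B)_{hC_p}\to NK(B)\to K^V(B)$, for a suitable action of $C_p$ on $NK(B)$.
\end{lem}

\begin{proof}
The augmentation splits $K(B[\cQ])$ equivariantly as the sum of $K(B^{\times p})$ and the twisted Nil-spectrum $NK(B^{\times p},\alpha)$. Since $K(B^{\times p})_{hC_p}\simeq K(B)$, it remains to identify $NK(B^{\times p},\alpha)$ with $NK(B)$.

Index the representable modules $P_i$ so that $t$ gives injections $P_{i+1}\to P_i$, with cokernels $S_i$. The objects $P_0,S_1,\dots,S_{p-1}$ generate the perfect complexes. For $1\le i,j\le p-1$ we have $R\Hom(P_0,S_j)=0$, and $R\Hom(S_i,S_j)$ is $B$ if $j=i$, is $B[-1]$ if $j=i+1$, and is zero otherwise. This is a semiorthogonal decomposition, and $\operatorname{End}(P_0)=B[t^p]$. Thus
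$$K(B[\cQ])\simeq K(B[t^p])\oplus K(B)^{p-1}.$$
By additivity, the summand $K(B^{\times p})$ corresponds to $K(B)\oplus K(B)^{p-1}$. The quotient is $NK(B)$.
\end{proof}

\begin{lem}\label{TCside}
The spectrum $\Sigma\THH(B)$ is a retract of $\TC^V(B)$, naturally in $B$.
\end{lem}

\begin{proof}
We have $\THH(B[\cQ])=\THH(B)\otimes B^{\mathrm{cyc}}(\cQ)_+$, and likewise for $\mathbb N$. The cyclic nerve of $\mathbb N$ is the disjoint union of its parts of weight $r\ge0$, and the part of weight $r\ge1$ is equivalent to $S^1/C_r$.

A simplex of $B^{\mathrm{cyc}}(\cQ)$ is a starting object together with a tuple of natural numbers whose sum is divisible by $p$. So $C_p$ acts freely on $B^{\mathrm{cyc}}(\cQ)$, and the quotient is the part of $B^{\mathrm{cyc}}(\mathbb N)$ of weight divisible by $p$. (This Galois cover is the counterpart of the identity in \cite{LPW} expressing Frobenius after Verschiebung as a sum of twisting functors.) It follows that
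$$X:=\THH^V(B)\simeq\THH(B)\otimes\Big(\coprod_{p\nmid r}S^1/C_r\Big)_+ .$$

On connective cyclotomic spectra, $\TC$ is exact and lowers connectivity by at most one. It therefore commutes with geometric realizations, and hence with homotopy orbits of $C_p$. Thus $\TC^V(B)=\TC(X)$.

The spectrum $X$ is connective and $p$-complete, so by \cite{NS}, $\TC(X)$ is the fibre of a map $X^{hS^1}\to(X^{tC_p})^{hS^1}$. The space $\coprod_{p\nmid r}S^1/C_r$ is a free one-dimensional $C_p$-complex, so $X^{tC_p}=0$. Hence $\TC^V(B)=X^{hS^1}$. The component $r=1$ contributes the retract $(\THH(B)\otimes S^1_+)^{hS^1}\simeq\Sigma\THH(B)$.
\end{proof}

\begin{prop}\label{connective}
If $NK_i(R)=0$ for all $i\le n$, then $\Phi(\HH)$ is $n$-connective.
\end{prop}

\begin{proof}
The functors $K^{\inf}(-[\cQ])$ and $K^{\inf}(-[t])$ are truncating invariants. By facts (1) and (4), $\Phi((K^{\inf})^V)=0$, and so $\Phi(\TC^V)\simeq\Phi(K^V)$. By Lemma \ref{Kside} and facts (2) and (3), $L_\cdh K^V=0$. Therefore
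$$\Phi(\TC^V)\simeq K^V(R).$$
The right side is $(n+1)$-connective by Lemma \ref{Kside}. Lemma \ref{TCside} now shows that $\Phi(\THH)$ is $n$-connective. So is $\Phi(\HH)=\Phi(\THH)\otimes_{\THH(k)}k$.
\end{proof}

\begin{rem}
In characteristic zero, the link between $K$-regularity and $\Phi(\HH)$ is due to \cite{CHW}, and \cite{CHWW} identifies $\Phi(\HH)$ with the typical piece of $NK$. That $\THH$ arises as a quotient by Verschiebung on homotopy orbits is a basic point of the theory of Antieau and Nikolaus \cite{AN}. For the comparison of $K$ with $\TC$ modulo cdh sheaves, see also \cite{EM}.
\end{rem}

\section{Depth of K\"ahler forms}\label{depthsec}

In this section and the next, $k$ is algebraically closed and $(R,\m,\kappa)$ is the local ring at a prime of a finitely generated $k$-algebra of dimension $d<p$. We put
$$h=\dim R,\qquad s=\operatorname{trdeg}_k\kappa,\qquad e=\dim_\kappa\m/\m^2,$$
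and we assume that $NK_i(R)=0$ for all $i\le n$, where $1\le n\le d$.

\subsection{Descent for forms.}

\begin{lem}\label{topvanish}
If $j>d$, then $H^q_\cdh(\Spec R,\Omega^j)=0$ for all $q$.
\end{lem}

\begin{proof}
For an $R$-scheme $Y$ of finite type, let $t(Y)$ be the largest transcendence degree over $k$ of a residue field of $Y$. We prove the vanishing for all $Y$ with $t(Y)\le d$.

Sections of the sheafification of $\Omega^j$ are detected on henselian valuation rings over $Y$. A map $\Spec\cV\to Y$ factors through a henselian valuation ring whose fraction field is algebraic over a residue field of $Y$. There $\Omega^j$ is both torsion and torsion-free. This settles the case $q=0$.

Suppose the claim fails. Choose a counterexample with $q$ least, and then with $t(Y)$ least. By descent for closed covers we may take $Y$ integral. For any proper birational $Y'\to Y$ with $Y'$ integral, the Mayer--Vietoris sequence shows that $H^q(Y)\to H^q(Y')$ is injective.

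A given class in $H^q(Y)$ dies on some cdh cover, hence on a Nisnevich cover of such a $Y'$. The terms of the \v Cech nerve of this cover are \'etale over $Y'$, so they have no cohomology in degrees $<q$. The class therefore dies on $Y'$, and so is zero.
\end{proof}

\begin{prop}\label{descent}
For $0\le j\le n-1$, the map $\Omega^j_R\to R\Gamma_\cdh(\Spec R,\Omega^j)$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
Since $p>d$, the formula $b_0\otimes\dots\otimes b_j\mapsto\frac1{j!}\,b_0\,db_1\cdots db_j$ defines a natural chain map
$$\HH(B)\longrightarrow\bigoplus_{j\le d}\Omega^j_B[j].$$
In degrees $j\le d$ it is left inverse to antisymmetrization. By fact (3), the cdh homotopy sheaves of its fibre are the sheaves $\Omega^j$ with $j>d$. Lemma \ref{topvanish} then gives
$$\pi_iL_\cdh\HH(R)=\bigoplus_{j\le d}H^{j-i}_\cdh(\Spec R,\Omega^j).$$

The map from $\HH_i(R)$ to this group lands in the summand $j=i$, and for $i\le d$ it factors through the surjection $\HH_i(R)\to\Omega^i_R$. By Proposition \ref{connective}, it is bijective for every integer $i\le n-1$. So for such $i$ the summands with $j\ne i$ vanish, and $\Omega^i_R=H^0_\cdh(\Spec R,\Omega^i)$.
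\end{proof}

\subsection{A Brian\c con--Skoda Lemma for forms.}

As $\kappa$ is infinite, we can choose a reduction $x=(x_1,\dots,x_h)$ of $\m$, so that $(x)\m^\nu=\m^{\nu+1}$ for large $\nu$. Also choose generators $y_1,\dots,y_e$ of $\m$, and elements $a_1,\dots,a_s$ of $R$ whose differentials give a basis of $\Omega^1_\kappa$. Since $k$ is perfect, the $dy_i$ and the $da_i$ together form a basis of $\Omega^1_R\otimes\kappa$. We abbreviate $da=da_1\wedge\dots\wedge da_s$.

For an $R$-algebra $B$, let $\Fil^w\Omega^j_B$ be the submodule generated by the forms
$$f\,dz_1\wedge\dots\wedge dz_b\wedge\eta,\qquad f\in\m^c,\quad z_1,\dots,z_b\in\m,\quad \eta\in\Omega^{j-b}_B,\quad b+c\ge w.$$
A wedge product of $j$ distinct basis elements contains at least $j-s$ of the $dy_i$. Hence
\begin{equation}\label{generation}
\Omega^j_R=\Fil^{j-s}\Omega^j_R .
\end{equation}

Write $\Kos(x;M)$ for the Koszul complex of $x$ on $M$. Let $\mathcal S^j(B)$ be the subcomplex of $\Kos(x;\Omega^j_B)$ whose term in homological degree $q$ is $\bigwedge^q\mathbb Z^h\otimes\Fil^{h+1-q}\Omega^j_B$.

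\begin{lem}\label{skoda}
For $j\le n-1$, the inclusion $\mathcal S^j(R)\to\Kos(x;\Omega^j_R)$ is zero on homology.
\end{lem}

\begin{proof}
By Proposition \ref{descent}, the target is unchanged by cdh sheafification. The inclusion therefore factors through $L_\cdh\mathcal S^j(R)$ in the derived category. Since $\mathcal S^j$ commutes with filtered colimits, it suffices by fact (2) to show that $\mathcal S^j(\cV)$ is acyclic for every valuation ring $\cV$ over $R$.

Only the submodules $\Fil^w$ with $w\ge1$ occur in $\mathcal S^j$. If $\m\cV=0$, they all vanish. Otherwise $\m\cV=(x)\cV$ is generated by one of the $x_i$, which we call $z$. From $d(uz)=z\,du+u\,dz$ we get
$$\Fil^w\Omega^j_\cV=z^w\Omega^j_\cV+z^{w-1}dz\wedge\Omega^{j-1}_\cV\qquad(w\ge1).$$
As $\Omega^j_\cV$ is torsion-free, multiplication by $z$ is a bijection $\Fil^w\to\Fil^{w+1}$ for $w\ge1$. These bijections identify $\mathcal S^j(\cV)$ with the Koszul complex of $x_1/z,\dots,x_h/z$ on $\Fil^1\Omega^j_\cV$. One of these elements is $1$, so the complex is acyclic.
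\end{proof}

The use of a Koszul complex that becomes exact on a blow-up goes back to Lipman and Teissier \cite{LiT}. The derived form imitated here is due to Ma, McDonald, R.G.\ and Schwede \cite{MMRS}, who prove it for functions.

\begin{prop}\label{depth}
The ring $R$ has the following two properties.
\begin{enumerate}
\item If $h\le n-2$, then $R$ is regular.
\item For $j\le n-1$, we have $\depth\Omega^j_R\ge j-s$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $e>h$, then $dy_1\wedge\dots\wedge dy_{h+1}$ lies in $\Fil^{h+1}\Omega^{h+1}_R$ and is nonzero modulo $\m$. But Lemma \ref{skoda}, applied to $H_0$, puts it in $(x)\Omega^{h+1}_R$. So $e=h$.

(2) Let $q\ge h+1-(j-s)$. By \eqref{generation}, the complexes $\mathcal S^j(R)$ and $\Kos(x;\Omega^j_R)$ have the same term in degree $q$. Thus every class in $H_q(x;\Omega^j_R)$ comes from $\mathcal S^j(R)$, and vanishes by Lemma \ref{skoda}. The depth of a nonzero finitely generated module is $h$ minus the top degree of its Koszul homology on a system of parameters.
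\end{proof}

\section{Duality in the middle degree}\label{duality}

We keep the notation of Section \ref{depthsec}. Assume in addition that $R$ is singular, that its punctured spectrum $U$ is regular, and that
\begin{equation}\label{range}
n\ge s+\lfloor h/2\rfloor+4 .
\end{equation}
Our goal is a contradiction. Note that $e\ge h+1$, and that $h\ge n-1\ge3$ by Proposition \ref{depth}(1).

\subsection{Two preliminary Lemmas.}

\begin{lem}\label{connected}
The scheme $U$ is connected.
\end{lem}

\begin{proof}
Suppose that $U=U_1\sqcup U_2$ with both parts nonempty. Their closures cover $\Spec R$ and meet only in the closed point. By Proposition \ref{descent} we have $R=H^0_\cdh(\Spec R,\cO)$. Descent for this closed cover gives $\m=I_1\oplus I_2$, where $I_1,I_2$ are nonzero ideals and $I_i$ vanishes on $U_i$.

Pick $z_i\in I_i\setminus\m I_i$. Then $z_1,z_2$ are linearly independent in $\m/\m^2$. So $dz_1\wedge dz_2\wedge da$ is a nonzero element of $\Omega^{s+2}_R$ that vanishes on $U$. But $s+2\le n-1$, so this module has positive depth by Proposition \ref{depth}(2).
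\end{proof}

Thus $U$ is irreducible and essentially smooth over $k$, and $\Omega^1_U$ is locally free of rank $\delta=h+s$. Let $\omega^\bullet$ be the dualizing complex of $R$, shifted so that its lowest cohomology module $\omega$ is in degree $0$. Then $\omega^\bullet|_U=\Omega^\delta_U$. Since $\omega$ satisfies $(S_2)$, we have $\omega=\Gamma(U,\Omega^\delta)$. Restriction to $U$ therefore defines a map
$$c:\Omega^\delta_R\longrightarrow\omega\longrightarrow\omega^\bullet .$$

For a finitely generated module $N$, put $D(N)=R\Hom_R(N,\omega^\bullet)$. Let $E$ be an injective hull of $\kappa$. Local duality and the self-duality of the Koszul complex give
\begin{align}
H^i(D(N))&\cong\Hom_R(H^{h-i}_\m(N),E),\label{localdual}\\
H_0\big(\Kos(x;D(N))\big)&\cong\Hom_R(N/(x)N,E).\label{kosdual}
\end{align}
Taking $N=R$ in \eqref{kosdual}, we see that $c$ induces an $R$-linear map
$$\bar c:\Omega^\delta_R\longrightarrow\Hom_R(R/(x),E)\subset E .$$

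\begin{lem}\label{residue}
The map $\bar c$ vanishes on $\Fil^{h+1}\Omega^\delta_R$.
\end{lem}

\begin{proof}
Let $\pi:Y\to\Spec R$ be the normalized blow-up of the closed point of $\Spec R_{\mathrm{red}}$. Put $L=\m\cO_Y=(x)\cO_Y$, an invertible ideal. The canonical sheaf $\omega_Y$ is reflexive, and equals $\Omega^\delta_Y$ on the regular locus.

If $z$ generates $L$ locally, then a product of $b\ge1$ differentials of elements of $\m$ is divisible by $z^{b-1}$. So every form in $\Fil^{h+1}\Omega^\delta_R$ gives a section of $L^h\otimes\omega_Y$ in codimension one, and hence on all of $Y$.

The terms $\bigwedge^q\mathbb Z^h\otimes L^{h-q}$ form a locally split exact subcomplex of $\Kos(x;\cO_Y)$, with $L^h$ in degree $0$. Consequently the map $L^h\otimes\omega_Y\to\Kos(x;\omega_Y)$ is zero in the derived category. Now apply $R\pi_*$ and compose with the trace $R\pi_*\omega_Y\to\omega^\bullet$. The trace is the identity over $U$, so it sends each of our sections to the image of the same form under $c$.
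\end{proof}

\subsection{The contradiction.}\label{contra}

Set $w=\lfloor h/2\rfloor+1$ and
$$M=\Omega^w_R,\qquad M'=\Omega^{\delta-w}_R,\qquad M''=\Omega^{w+s+2}_R .$$
By \eqref{range}, both $\delta-w$ and $w+s+2$ are at most $n-1$. Proposition \ref{depth}(2) gives
$$\depth M'\ge h-w,\qquad\depth M''\ge w+2 .$$
The wedge product followed by $c$ defines a map $\varphi:M\to D(M')$, which is a quasi-isomorphism over $U$. Let $F$ be its fibre.

\vskip 5pt
\noindent\underline{Step 1: a minimal generator of $M$ comes from $F$.}
For a multi-index $I$ with $|I|=w$, let $dy_I$ be the corresponding product of the $dy_i$. Consider the forms $\zeta=\sum r_I\,dy_I$ with $r_I\in R$. Under \eqref{kosdual}, the image of $\zeta$ in $H_0(\Kos(x;D(M')))$ is the homomorphism
$$\eta\longmapsto\bar c(\zeta\wedge\eta),\qquad\eta\in M'.$$

We have $\zeta\in\Fil^w$, and $M'=\Fil^{h-w}M'$ by \eqref{generation}. By Lemma \ref{residue}, the element $\bar c(\zeta\wedge\eta)$ is killed by $\m$, so it lies in the socle $\kappa$ of $E$. It thus depends only on the $r_I$ modulo $\m$. By the same Lemma, it vanishes when $\eta\in\Fil^{h-w+1}M'$.

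The quotient $M'/\Fil^{h-w+1}M'$ is a $\kappa$-vector space spanned by the forms $da\wedge dy_J$ with $|J|=h-w$. We therefore obtain a $\kappa$-linear map from the space of coefficients $(r_I\bmod\m)$, of dimension $\binom ew$, to a space of dimension at most $\binom e{h-w}$. Since $h-w<w$ and $w+(h-w)<e$, we have
$$\binom ew>\binom e{h-w}.$$
So there is a form $\zeta$ in the kernel for which some coefficient $r_{I_0}$ is a unit. Its class in $M/(x)M$ lifts to $H_0(\Kos(x;F))$.

\vskip 5pt
\noindent\underline{Step 2: every map $F\to M''$ is zero.}
By \eqref{localdual} and the bound on $\depth M'$, the complex $D(M')$ has cohomology only in degrees $0,\dots,w$. Hence $F$ has cohomology only in degrees $0,\dots,w+1$. These cohomology modules have finite length, because $F|_U=0$. Since $\depth M''\ge w+2$, we have $\operatorname{Ext}^i_R(N,M'')=0$ for all $N$ of finite length and all $i\le w+1$. It follows that $\Hom(F,M'')=0$ in the derived category.

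\vskip 5pt
\noindent\underline{Step 3: conclusion.}
As $h\ge3$, we have $e\ge h+1\ge w+2$. Choose distinct indices $i,i'$ outside $I_0$, and put $\theta=dy_i\wedge dy_{i'}\wedge da$. By Step 2, the composite
$$F\longrightarrow M\xrightarrow{\ \wedge\theta\ }M''$$
is zero. By Step 1, it follows that $\zeta\wedge\theta\in(x)M''$. On the other hand, in $M''\otimes\kappa=\bigwedge^{w+s+2}(\Omega^1_R\otimes\kappa)$, the coefficient of the basis vector $dy_{I_0}\wedge\theta$ in $\zeta\wedge\theta$ is the residue of the unit $r_{I_0}$. This is the required contradiction.

\subsection{Proof of Theorem C}

The vanishing of $NK_i$ passes to \'etale extensions \cite{vdK}, to filtered colimits, and to localizations \cite{Vo}; see also \cite[Chapter V, \S8]{Kbook}. Extending the perfect ground field to its algebraic closure does not change the numbers $h$ and $s$ attached to the components of the singular locus. So we may assume that $k$ is algebraically closed.

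The ring $R=A_\p$ then satisfies the hypotheses of Section \ref{depthsec}. It is singular, and its punctured spectrum is regular. Proposition \ref{depth}(1) gives $h\ge n-1$. By Section \ref{contra}, the inequality \eqref{range} fails, which means that $s+\lfloor h/2\rfloor\ge n-3$. This proves {\bf Theorem C}. \qed

\subsection{Proofs of Theorems A and B}\label{AB}

In each theorem we may take $n$ to be the least integer allowed. If $n\ge d+1$, then $A$ is regular by \cite[Theorem A]{KST}. This happens only for $d\le7$ in {\bf Theorem A}, and only for $d\le6$ in {\bf Theorem B}. So let $n\le d$. Suppose that $A$ is singular, and apply {\bf Theorem C} to a generic point of its singular locus.

Since $s\le d-h$, the second inequality gives $h\le2(d-n+3)$. Together with $h\ge n-1$, this yields $3n\le2d+7$, contrary to the hypothesis of {\bf Theorem A}.

If the singular locus is finite, then $s=0$. The second inequality gives $n\le\lfloor d/2\rfloor+3$, contrary to the hypothesis of {\bf Theorem B}. \qed

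\section{Concluding Remarks}\label{concluding}

\subsection{Small characteristic}

Proposition \ref{connective} holds for every $p$. The hypothesis $p>d$ enters only in Proposition \ref{descent}, where it splits $L_\cdh\HH$ into its Hodge pieces. For smaller $p$, the cdh cohomology groups of different sheaves $\Omega^j$ could cancel in the Hochschild--Kostant--Rosenberg spectral sequence, and we do not know how to exclude this.

\vskip 7pt
\noindent{\bf Question:} Does Proposition \ref{descent} remain true when $p\le d$? If so, Theorems A, B and C hold in every positive characteristic.

\subsection{The optimal bound}

The gap between the ratios $2/3$ and $1/2$ comes from the term $-s$ in Proposition \ref{depth}(2). This term records the differentials of the residue field, which have weight zero for our filtration.

\vskip 7pt
\noindent{\bf Question:} Does {\bf Theorem B} hold without the assumption on the singular locus?
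\vskip 7pt

The argument of Section \ref{duality} needs two complementary degrees in the range of Proposition \ref{descent}, so it cannot go below $d/2$. The truth may be much smaller: we know no singular variety that is affine and $K_2$-regular.

\begin{thebibliography}{MMRS}

\bibitem[AN]{AN} B. Antieau and T. Nikolaus, \emph{Cartier modules and cyclotomic spectra}, J. Amer. Math. Soc. 34 (2021).

\bibitem[CHW]{CHW} G. Corti\~nas, C. Haesemeyer and C. Weibel, \emph{$K$-regularity, cdh-fibrant Hochschild homology, and a conjecture of Vorst}, J. Amer. Math. Soc. 21 (2008).

\bibitem[CHWW]{CHWW} G. Corti\~nas, C. Haesemeyer, M. Walker and C. Weibel, \emph{Bass' $NK$ groups and cdh-fibrant Hochschild homology}, Invent. Math. 181 (2010).

\bibitem[DW]{DW} B. Dayton and C. Weibel, \emph{$K$-theory of hyperplanes}, Trans. Amer. Math. Soc. 257 (1980).

\bibitem[DGM]{DGM} B. Dundas, T. Goodwillie and R. McCarthy, \emph{The local structure of algebraic $K$-theory}, Springer, 2013.

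\bibitem[EHIK]{EHIK} E. Elmanto, M. Hoyois, R. Iwasa and S. Kelly, \emph{Cdh descent, cdarc descent, and Milnor excision}, Math. Ann. 379 (2021).

\bibitem[EM]{EM} E. Elmanto and M. Morrow, \emph{Motivic cohomology of equicharacteristic schemes}, arXiv:2309.08463.

\bibitem[Fa]{Fa} F. T. Farrell, \emph{The nonfiniteness of Nil}, Proc. Amer. Math. Soc. 65 (1977).

\bibitem[GK]{GK} O. Gabber and S. Kelly, \emph{Points in algebraic geometry}, J. Pure Appl. Algebra 219 (2015).

\bibitem[GR]{GR} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem[GH]{GH} T. Geisser and L. Hesselholt, \emph{On a conjecture of Vorst}, Math. Z. 270 (2012).

\bibitem[HHW]{HHW} C. Haesemeyer and G. Henderson-Walshe, \emph{$K_2$-regularity is equivalent to smoothness for toric varieties}, arXiv:2608.27761.

\bibitem[HW]{HW} C. Haesemeyer and C. Weibel, \emph{$K_2$-regularity and normality}, arXiv:2501.01567.

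\bibitem[vdK]{vdK} W. van der Kallen, \emph{Descent for the $K$-theory of polynomial rings}, Math. Z. 191 (1986).

\bibitem[KM]{KM} S. Kelly and M. Morrow, \emph{$K$-theory of valuation rings}, Compos. Math. 157 (2021).

\bibitem[KST]{KST} M. Kerz, F. Strunk and G. Tamme, \emph{Towards Vorst's conjecture in positive characteristic}, Compos. Math. 157 (2021).

\bibitem[LPW]{LPW} J.-F. Lafont, S. Prassidis and K. Wang, \emph{Revisiting Farrell's nonfiniteness of Nil}, Ann. $K$-Theory 1 (2016).

\bibitem[LT]{LT} M. Land and G. Tamme, \emph{On the $K$-theory of pullbacks}, Ann. of Math. 190 (2019).

\bibitem[LiT]{LiT} J. Lipman and B. Teissier, \emph{Pseudo-rational local rings and a theorem of Brian\c con--Skoda about integral closures of ideals}, Michigan Math. J. 28 (1981).

\bibitem[MMRS]{MMRS} L. Ma, P. McDonald, R. R.G. and K. Schwede, \emph{The Brian\c con--Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in excellent rings}, arXiv:2510.11540.

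\bibitem[NS]{NS} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem[SS]{SS} M. Satriano and W. Shen, \emph{$K$-regularity for finite quotient singularities}, arXiv:2609.21043.

\bibitem[Sh]{Sh} W. Shen, \emph{On higher Du Bois singularities and $K$-regularity}, arXiv:2504.12402.

\bibitem[Voe]{Voe} V. Voevodsky, \emph{Unstable motivic homotopy categories in Nisnevich and cdh-topologies}, J. Pure Appl. Algebra 214 (2010).

\bibitem[Vo]{Vo} T. Vorst, \emph{Localization of the $K$-theory of polynomial extensions}, Math. Ann. 244 (1979).

\bibitem[We1]{We} C. Weibel, \emph{Mayer--Vietoris sequences and module structures on $NK_*$}, Lecture Notes in Math. 854, Springer, 1981.

\bibitem[We2]{Kbook} C. Weibel, \emph{The $K$-book}, Grad. Stud. Math. 145, Amer. Math. Soc., 2013.

\end{thebibliography}

\end{document}
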